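\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\Db}{\overline D}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\theenumi}{\alph{enumi}}

\title[Exact Hausdorff measure in the exponential family]
{Exact Hausdorff measure of escaping sets and Julia sets in the exponential family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every exponential map and every gauge function we decide whether the Hausdorff
measure of the escaping set is zero, positive and $\sigma$-finite, or not
$\sigma$-finite, and we compute the measure whenever it is $\sigma$-finite. The critical
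gauge is $t^2\,2^{\log^*(1/t)}$. The same results hold for the Julia set of a map with
an attracting or parabolic cycle, where the critical measure is locally finite. They
fail for some maps with a Siegel disc.
\end{abstract}

\maketitle

\section{Main results and outline}

\subsection{Introduction and main results}

For $\lambda\in\C\setminus\{0\}$ put $E_\lambda(z):=\lambda e^z$. The \emph{Fatou set} of
$E_\lambda$ is the largest open set on which the iterates $E_\lambda^n$ are normal, and
the \emph{Julia set} $\J(E_\lambda)$ is its complement. The \emph{escaping set}
$I(E_\lambda)$ consists of the points whose orbits tend to $\infty$. It is contained in
$\J(E_\lambda)$ and has zero area \cite{EL}.

By a \emph{gauge function} we mean a non-decreasing, right-continuous function
$h:[0,\varepsilon)\to[0,\infty)$ with $h(0)=0$. The \emph{Hausdorff measure} $\HH^h(A)$
is the limit, as $\delta\to0$, of the infimum of $\sum_j h(\diam A_j)$ over all
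countable covers of $A$ by sets $A_j$ of diameter less than $\delta$.

McMullen \cite{McM} proved that $I(E_\lambda)$ and $\J(E_\lambda)$ have Hausdorff
dimension two. Peter \cite{P1} posed the problem of characterizing the gauge functions
which give these sets zero or infinite measure, and he found the relevant scale. Fix
$\lambda_0\in(0,1/e)$, let $\beta$ be the real repelling fixed point of $E_{\lambda_0}$,
and let $\Phi$ be its K\oe nigs function, which is increasing on $[\beta,\infty)$ and
satisfies $\Phi\circ E_{\lambda_0}=\beta\Phi$ there. Put
\[
h_\gamma(t):=t^2\Phi(1/t)^\gamma,\qquad \gamma_0:=\log2/\log\beta .
\]
Peter showed that $\HH^{h_\gamma}$ is not $\sigma$-finite on $I(E_\lambda)$ if
$\gamma>\gamma_0$, and that $\HH^{h_\gamma}(\J(E_\lambda))=0$ if $\gamma<\gamma_0$ and
$0<\lambda<1/e$. For other maps with an attracting cycle, and for the escaping sets of
arbitrary exponential maps, he obtained zero measure below a threshold depending on
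$\lambda$. (In \cite{P2} the result is quoted with the threshold $\gamma_0$ for all maps
with an attracting cycle.) These results leave open the exponent $\gamma_0$ itself, all
gauge functions close to $h_{\gamma_0}$, and gauge functions which oscillate around it.

Let $\log^*x$ be the least integer $n\ge0$ with $x\le\exp^n(1)$, and define
\[
h_*(t):=t^2\,2^{\log^*(1/t)},\qquad L(h):=\liminf_{t\to0}\frac{h(t)}{h_*(t)} .
\]
The quotient $h_{\gamma_0}/h_*$ stays between two positive constants near $0$ (see
section 2). Our first result solves Peter's problem for escaping sets, with no
restriction on $\lambda$ or $h$.

\begin{theorem}\label{main1}
Let $\lambda\ne0$, let $h$ be a gauge function, and let $U$ be an open set which meets
$\J(E_\lambda)$.
\begin{enumerate}
\item If $L(h)=0$, then $\HH^h(I(E_\lambda))=0$.
\item If $0<L(h)<\infty$, then $\HH^h$ is $\sigma$-finite on $I(E_\lambda)$ and
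$\HH^h(I(E_\lambda)\cap U)>0$.
\item If $L(h)=\infty$, then $\HH^h$ is not $\sigma$-finite on $I(E_\lambda)\cap U$.
\end{enumerate}
\end{theorem}

Since $I(E_\lambda)$ is $2\pi i$-periodic, its total measure in case (b) is infinite. The
measure can in fact be computed. For $z\in I(E_\lambda)$ let
\[
N(z,t):=\min\{n\ge0:|E_\lambda^n(z)|\ge1/t\},\qquad
\Lambda_h(z):=\liminf_{t\to0}\frac{h(t)}{t^2\,2^{N(z,t)}} .
\]

\begin{theorem}\label{main2}
Let $\lambda\ne0$ and let $R$ be a large integer. For each $k\ge0$, the restriction of
$2^n$ times area to $\{z:\Re E_\lambda^j(z)>R\text{ for }k\le j\le n\}$ converges
vaguely, as $n\to\infty$, to a Radon measure $\nu_k$. The $\nu_k$ increase to a
$\sigma$-finite measure $\nu$ concentrated on $I(E_\lambda)$. For every gauge function
$h$ with $L(h)<\infty$ and every Borel set $A$,
\[
\HH^h(A\cap I(E_\lambda))=\frac4\pi\int_A\Lambda_h\,d\nu .
\]
\end{theorem}

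We turn to Julia sets. If $\J(E_\lambda)\neq\C$, then $E_\lambda$ has an attracting
cycle, a parabolic cycle or a Siegel disc. In the first two cases the answer is again
complete.

\begin{theorem}\label{main3}
Suppose that $E_\lambda$ has an attracting or a parabolic cycle. Then
$\HH^h(\J(E_\lambda)\setminus I(E_\lambda))=0$ whenever $L(h)<\infty$, so that Theorems
\ref{main1} and \ref{main2} hold with $\J(E_\lambda)$ in place of $I(E_\lambda)$. If $U$
is a bounded open set which meets $\J(E_\lambda)$, there is $C=C(\lambda,U)$ such that
\[
C^{-1}L(h)\le\HH^h(\J(E_\lambda)\cap U)\le C\,L(h)
\]
for all gauge functions $h$.
\end{theorem}

In particular $0<\HH^{h_{\gamma_0}}(\J(E_\lambda)\cap U)<\infty$. The theorem cannot be
extended to the third case.

\begin{theorem}\label{main4}
Let $h$ be a gauge function with $h(t)/t^2\to\infty$ as $t\to0$. Then there is $\lambda$
such that $E_\lambda$ has an invariant Siegel disc and $\HH^h$ is not $\sigma$-finite on
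$\J(E_\lambda)$.
\end{theorem}

The condition on $h$ is necessary here, since otherwise $\HH^h$ is $\sigma$-finite on
$\C$. We do not determine the measure of the Julia set for an individual Siegel
parameter, and we do not decide whether it can have positive area.

Gauge functions for escaping sets have also been studied by Peter \cite{P2} for
functions of finite order, by Bergweiler and Peter \cite{BP} for prescribed rates of
escape, and by Bergweiler and Wang \cite{BW} for hairs without endpoints. Urba\'nski and
Zdunik \cite{UZ} proved that $\J(E_\lambda)\setminus I(E_\lambda)$ has dimension less
than two if there is an attracting cycle. We do not use this result.

The observation that each iteration loses half of the area, and its link with the gauge,
are due to McMullen and Peter. We show that the errors in this count are summable by an
estimate of the kind introduced by Lasota and Yorke \cite{LY}. The proof of Theorem
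\ref{main4} lowers the conformal radius of a Siegel disc by successive perturbations, as
in the work of Avila, Buff and Ch\'eritat \cite{ABC} and Geyer \cite{G}. Keeping track of
the orbits which avoid the inner part of the disc is an idea from Buff and Ch\'eritat
\cite{BC}.

\subsection{Outline of the paper}
Section 2 contains notation and elementary tools. In section 3 we construct $\nu$ and
compute its density at typical points, which gives the estimate from below. Section 4
gives the estimate from above, first for escaping sets and then for Julia sets. In
section 5 we deduce Theorems \ref{main1}--\ref{main3} and treat Siegel discs.

\section{Notations and preliminaries}

\subsection{Notations}
We fix $\lambda$ and write $E$, $I$, $\J$ for $E_\lambda$, $I(E_\lambda)$,
$\J(E_\lambda)$. The closure of the orbit of $0$ is denoted by $P$. Open and closed discs
are written $D(z,r)$ and $\Db(z,r)$. The area of $A$ is $|A|$, its indicator function is
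$1_A$, and integrals without a specified measure are area integrals. For points $z$ and
$\zeta$ we put $z_n:=E^n(z)$, $\zeta_n:=E^n(\zeta)$ and
\[
x_n:=\Re z_n,\qquad b_n:=\log|z_n|,\qquad d_n:=|(E^n)'(z)|=|z_1\cdots z_n| .
\]
Thus $b_{n+1}=x_n+\log|\lambda|$. Constants $C$ may change from line to line. They may
depend on $\lambda$, on $R$ and on the point or bounded set which has been fixed, but
never on $h$.

\subsection{Basic results}
The following facts are standard; see \cite{EL} and \cite{B}.

\begin{lemma}\label{facts}
Repelling periodic points are dense in $\J$. If an open set $U$ meets $\J$ and
$K\subset\C\setminus\{0\}$ is compact, then $E^n(U)\supset K$ for large $n$. If the Fatou
set is not empty, then it is dense, its components are simply connected, and one of the
following holds. Either it is the basin of a single attracting or parabolic cycle, and
contains $0$; or it consists of the preimages of a single cycle of Siegel discs, and
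$0\in\J$.
\end{lemma}

\begin{lemma}\label{growth}
Let $\alpha\ge1$ and let $(u_n)$ be a sequence of positive numbers.
\begin{enumerate}
\item If $u_{n+1}\le e^{\alpha u_n}$ for all $n$, then $\log^*u_n\le n+C$, where $C$
depends only on $\alpha$ and an upper bound for $u_0$.
\item If $u_n\to\infty$ and $u_{n+1}\ge e^{u_n/\alpha}$ for large $n$, then
$\log^*u_n\ge n-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $v_n:=\max\{2\alpha u_n,2\log2\alpha\}$ satisfies $v_{n+1}\le e^{v_n}$. In (b),
$v_n:=u_n/(2\alpha)$ satisfies $v_{n+1}\ge e^{v_n}$ for large $n$. Now use
$\log^*e^v=\log^*v+1$ for $v>0$.
\end{proof}

Taking $u_n=\max\{1,|z_n|,d_n\}$ we obtain, uniformly for $z$ in a bounded set,
\begin{equation}\label{max}
\log^*|z_n|\le n+C,\qquad \log^*d_n\le n+C .
\end{equation}
For $u_n=E_{\lambda_0}^n(2\beta)$ we have $\log^*u_n=n+O(1)$ and
$\Phi(u_n)^{\gamma_0}=2^n\Phi(u_0)^{\gamma_0}$. As $\Phi$ is increasing, $h_{\gamma_0}$
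and $h_*$ are comparable. Note also that for fixed $s>0$ we have
$|\log^*(sx)-\log^*x|\le1$ if $x$ is large.

\begin{lemma}\label{distortion}
Let $z\in I$. If $n$ is large and $rd_{n-1}\le1/8$, then
\[
\left|\frac{(E^j)'(\zeta)}{(E^j)'(z)}-1\right|\le\frac23
\quad\text{and}\quad|\zeta_j-z_j|\le2rd_j
\qquad(\zeta\in\Db(z,r),\ 0\le j\le n).
\]
Moreover, $E^n$ is injective on $D(z,r)$ and $E^n(D(z,r))\supset D(z_n,rd_n/3)$.
\end{lemma}

\begin{proof}
Since $d_{l+1}/d_l\to\infty$, we have $\sum_{l<n}d_l\le2d_{n-1}$ for large $n$. The
quotient of the derivatives equals $\exp\sum_{l<j}(\zeta_l-z_l)$. By induction on $j$,
the exponent has modulus at most $4rd_{n-1}\le1/2$. This gives the first inequality, and
integration gives the second. Integration also shows that
$|E^n(\zeta)-E^n(\zeta')|\ge d_n|\zeta-\zeta'|/3$ on $\Db(z,r)$, which implies the rest.
\end{proof}

We use the density theorems for Hausdorff measures in the following form.

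\begin{lemma}\label{density}
Let $\sigma$ be a Radon measure on $\C$, regarded as an outer measure, let $A\subset\C$
and let $0<c<\infty$.
\begin{enumerate}
\item Suppose that for each $z\in A$ we have $c\,\sigma(B)\le h(\diam B)$ for all compact
convex sets $B\ni z$ of sufficiently small positive diameter. Then
$\HH^h(A)\ge c\,\sigma(A)$.
\item Suppose that for each $z\in A$ there are arbitrarily small $t>0$ with
$h(t)\le c\,\sigma(\Db(z,t/2))$. Then $\HH^h(A)\le c\,\sigma(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The hypothesis implies that $\sigma$ has no atoms in $A$. Let $A_\delta$ be the set
of $z\in A$ for which the inequality holds whenever $\diam B<\delta$. Replacing the sets
of a cover by their closed convex hulls, we get $c\,\sigma(A_\delta)\le\HH^h(A)$. Let
$\delta\to0$.

(b) Besicovitch's covering theorem \cite[Theorem 2.7]{M}, applied to the discs from the
hypothesis, shows that $\sigma$-null subsets of $A$ are $\HH^h$-null. Let $G\supset A$
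be open. By Vitali's theorem for Radon measures \cite[Theorem 2.8]{M}, $\sigma$-almost
all of $A$ is covered by disjoint such discs, as small as we please and contained in $G$.
Hence $\HH^h(A)\le c\,\sigma(G)$.
\end{proof}

Finally, we need the transfer operator
\[
T\psi(w):=\sum_{E(z)=w}\psi(z)\,|E'(z)|^{-2}.
\]
Since $E$ has no critical points, $T$ preserves $C_c(\C)$ and $C_c^1(\C)$. The change of
variables formula gives $\int\psi\cdot(u\circ E^n)=\int u\,T^n\psi$. Differentiating each
term of $T^n\psi$ and changing variables, we find
\begin{equation}\label{grad}
\int|\nabla T^n\psi|\le
\int\frac{|\nabla\psi|+2|\psi|\,|(E^n)''/(E^n)'|}{|(E^n)'|}
\qquad(\psi\in C^1_c(\C)).
\end{equation}
To pass from test functions to a convex set $B$ of diameter $t\in(0,\infty)$, note that
for $0<\eta<t$ the $\eta$-neighborhood of $\partial B$ has area $O(t\eta)$. Hence there
are $\psi^\pm\in C^1_c(\C)$ which agree with $1_B$ outside this neighborhood and satisfy
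\begin{equation}\label{squeeze}
0\le\psi^-\le1_B\le\psi^+\le1,\qquad\int|\nabla\psi^\pm|\le Ct ,
\end{equation}
with an absolute constant $C$.

\section{The estimate from below}

\subsection{Preparations}
Let $R$ be a large integer, $H:=\{z:\Re z>R\}$, and
\[
S_n:=\{z:z_j\in H\text{ for }0\le j\le n\},\qquad\varphi_n:=2^n1_{S_n}.
\]
Then $\varphi_0=1_H$ and $\varphi_{n+1}=2\cdot1_H\cdot(\varphi_n\circ E)$.

\begin{lemma}\label{limit}
For every sufficiently large $R$, the measures with densities $\varphi_n$ converge
vaguely to a $2\pi i$-periodic Radon measure $\mu$, and
\begin{equation}\label{disc}
\Big|\int\psi\,d\mu-\int\psi\varphi_n\Big|\le C2^{-n}\int|\nabla\psi|
\qquad(n\ge0,\ \psi\in C_c^1(\C)).
\end{equation}
\end{lemma}

\begin{proof}
For bounded measurable $u$ let $\|u\|$ be the supremum of $|\int u\psi|$ over all
$\psi\in C_c^1(\C)$ with $\int|\nabla\psi|\le1$. We claim that
\begin{equation}\label{contract}
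\|2\cdot1_H\cdot(u\circ E)\|\le\tfrac12\|u\| .
\end{equation}
Fix such a $\psi$. Integration along horizontal lines gives
$\int_{\mathbb R}|\psi(x+iy)|\,dy\le1$ for every $x$. Let $\chi$ be a smooth
non-decreasing function of $\Re z$ which vanishes outside $H$ and equals $1$ for large
$\Re z$. It follows that $\int|\nabla(\chi\psi)|\le2$ and
$\int|\chi\psi|e^{-\Re z}\le e^{-R}$. By \eqref{grad},
\[
\Big|\int\chi\psi\cdot(u\circ E)\Big|\le\|u\|\int|\nabla T(\chi\psi)|
\le\frac{4\|u\|}{|\lambda|e^R}.
\]
Letting $\chi\to1_H$ we obtain \eqref{contract}, provided that $|\lambda|e^R\ge16$.

Now let $u:=\varphi_1-\varphi_0$. This function is bounded and $2\pi i$-periodic. Its
mean $\bar u(x)$ over a vertical period is $0$ for $x\le R$ and
$-\frac2\pi\arcsin(R/(|\lambda|e^x))$ for $x>R$. Hence
\[
V_1(x+iy):=\int_{-\infty}^x\bar u(s)\,ds,\qquad
V_2(x+iy):=\int_0^y\big(u(x+is)-\bar u(x)\big)\,ds
\]
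are bounded, and $u=\partial_xV_1+\partial_yV_2$ as distributions. So $\|u\|<\infty$, and
\eqref{contract} yields $\|\varphi_{n+1}-\varphi_n\|\le C2^{-n}$. Thus
$\int\psi\varphi_n$ converges for every $\psi\in C_c^1(\C)$. Since $\varphi_n\ge0$, the
lemma follows.
\end{proof}

By \eqref{disc} and \eqref{squeeze}, every bounded convex set $B$ satisfies
\begin{equation}\label{convex}
\big|\mu(B)-2^n|S_n\cap B|\big|\le C2^{-n}\diam B\qquad(n\ge0).
\end{equation}
In particular, $\mu$ vanishes on lines, and $|S_n\cap B|=O(2^{-n})$ for fixed $B$.

Define Radon measures $\nu_k$ by
\begin{equation}\label{nuk}
\int\psi\,d\nu_k:=2^k\int T^k\psi\,d\mu .
\end{equation}
This formula extends to all Borel functions $\psi\ge0$. By Lemma \ref{limit}, $\nu_k$ is
the vague limit of $2^k\varphi_{n-k}\circ E^k$, so it is the measure described in Theorem
\ref{main2}. The recursion for $\varphi_n$ and $\mu(\partial H)=0$ give $\mu=1_H\nu_1$.
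Inserting this into \eqref{nuk} we get $\nu_k=(1_H\circ E^k)\,\nu_{k+1}$, and hence
\begin{equation}\label{restrict}
\nu_k\text{ is the restriction of }\nu_n\text{ to }
\{\zeta:\zeta_j\in H\text{ for }k\le j<n\}\qquad(n>k).
\end{equation}
So the $\nu_k$ increase to a $\sigma$-finite measure $\nu$, and $\nu_k$ is the
restriction of $\nu$ to $\{\zeta:\zeta_j\in H\text{ for }j\ge k\}$. In particular
$\nu=\nu_k$ on
\[
I_k:=\{z\in I:x_j>R+1\text{ for all }j\ge k\}.
\]
These Borel sets increase to $I$. By \eqref{convex} with $n=0$, some closed disc in $H$
has positive $\mu$-measure. Lemma \ref{facts} and \eqref{nuk} therefore show that
\begin{equation}\label{support}
\nu(U)>0\quad\text{for every open set $U$ which meets }\J .
\end{equation}

We call a point $z\in I$ \emph{regular} if $x_{n+1}\ge|z_{n+1}|/\log x_n$ for all large
$n$.

\begin{lemma}\label{typical}
Let $R$ be sufficiently large and let $(a_j)_{j\ge1}$ be a real sequence. Then
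$\nu$-almost every point $z$ belongs to $I$, is regular, and satisfies
\begin{equation}\label{avoid}
|b_n-a_j|>\sqrt{b_n}\qquad\text{for all large $n$ and all }j\le3^{n+1}.
\end{equation}
\end{lemma}

\begin{proof}
For an integer $m\ge R$ let $Q_m:=\{z:m\le\Re z<m+1,\ 0\le\Im z<2\pi\}$ and
$\rho_m:=|\lambda|e^m$. The map $E$ sends $Q_m$ bijectively onto the annulus
$\rho_m\le|w|<e\rho_m$. This annulus meets at most $e\rho_m/\pi+2\le\rho_m$ of the
translates $Q_l+2\pi ip$ of any given $Q_l$. So for a $2\pi i$-periodic Borel function
$v\ge0$,
\begin{equation}\label{avg}
\int_{Q_m}v\circ E\,d\mu=2\int_{\rho_m\le|w|<e\rho_m}\frac{v(w)}{|w|^2}\,d\mu(w)
\le\frac2{\rho_m}\sum_{R\le l\le e\rho_m}\int_{Q_l}v\,d\mu .
\end{equation}
Put $[v]:=\sup_{m\ge R}\big(\log m\int_{Q_m}v\,d\mu\big)$. The right side of \eqref{avg}
is at most $C[v]/\log\rho_m$ with an absolute constant $C$. Hence $[v\circ E]\le[v]/10$
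if $R$ is large. If $K$ is compact, then $T^k1_K$ is bounded and has compact support. It
follows from \eqref{nuk} that
\begin{equation}\label{BC}
\nu_k(K\cap E^{-n}(A))\le C(K,k)\,10^{-n}[1_A]\qquad(n\ge k)
\end{equation}
for every $2\pi i$-periodic Borel set $A$.

The numbers $\mu(Q_l)$ are bounded, by \eqref{convex}. So \eqref{avg} shows that for
every interval $X$ of length $s$,
\begin{equation}\label{interval}
\mu\{z\in Q_m:\Re z_1\in X\}\le C(s+1)/\rho_m .
\end{equation}
Let $A:=\{z\in H:x_1<|z_1|/\log x_0\}$. For $\mu$-almost every $z\in A\cap Q_m$ we have
$0<x_1<e\rho_m/\log m$, so $[1_A]<\infty$ by \eqref{interval}. Next let
$A_a:=\{z:b_2\ge0,\ |b_2-a|\le\sqrt{b_2}\}$. On $Q_m$ we have
$b_2=x_1+\log|\lambda|\le C\rho_m$. So for $z\in A_a\cap Q_m$ the number $x_1$ lies in a
fixed interval of length $C\sqrt{\rho_m}$, and $[1_{A_a}]\le C$ uniformly in $a$.

By \eqref{BC} and the Borel--Cantelli lemma, $\nu_k$-almost every $z$ has the following
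properties for all large $n$: $z_n\in H$, $z_n\notin A$, and $z_{n-2}\notin A_{a_j}$ for
$j\le3^{n+1}$. The first two give $x_{n+1}\ge|\lambda|e^{x_n}/\log x_n\ge2x_n$, so $z$
escapes and is regular. The third is \eqref{avoid}.
\end{proof}

\subsection{The density of the limit measure}
Let $z$ be regular. For large $n$ we have $x_{n+1}\ge e^{x_n/2}$ and
$b_n-\log\log x_{n-1}\le\log x_n\le b_n$. Consequently
\begin{equation}\label{reg}
\log b_n\sim b_{n-1},\qquad\log d_n=b_1+\dots+b_n=b_n+O(\log b_n).
\end{equation}
Lemma \ref{growth} gives $\log^*|z_n|=n+O(1)$, and so $N(z,t)=\log^*(1/t)+O(1)$. Thus
there is $c(z)>0$, independent of $h$, such that
\begin{equation}\label{compare}
c(z)L(h)\le\Lambda_h(z)\le L(h)/c(z).
\end{equation}
For large $n$ define the scales
\[
s_n:=\exp(-b_n+\sqrt{b_n}),\qquad s_n':=\exp(-b_n-\sqrt{b_n}),
\]
so that $s_{n+1}<s_n'<1/|z_n|<s_n$.

\begin{lemma}\label{local}
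Let $z\in I_k$ be regular. As $n\to\infty$ we have
\[
\nu_k(B)=2^n\big(|B\cap E^{-n}(H)|+o(t^2)\big)
\]
uniformly for compact convex sets $B\ni z$ of diameter $t\in[s_n,s_{n-1}]$. If in
addition $t\le s_{n-1}'$ and $n$ is large, then $B\subset E^{-n}(H)$.
\end{lemma}

\begin{proof}
Let $W:=D(z,3s_{n-1})$. By \eqref{reg},
\[
s_{n-1}d_{n-2}\to0,\qquad
s_{n-1}d_{n-1}=\exp\big(\sqrt{b_{n-1}}+O(\log b_{n-1})\big)=o(b_n^{1/4}).
\]
So Lemma \ref{distortion} applies to $W$ with $n-1$ in place of $n$. For $\zeta\in W$ it
gives $|\zeta_j-z_j|<1$ if $j\le n-2$, and $|\zeta_{n-1}-z_{n-1}|\le b_n^{1/4}$. Since
$x_{n-1}=b_n+O(1)$, we have $\zeta_j\in H$ for $k\le j<n$. By \eqref{restrict},
$\nu_k=\nu_n$ on $W$. The same lemma and \eqref{reg} show that on $W$
\[
\log|(E^n)'|=b_n+O(b_n^{1/4}),\qquad
\left|\frac{(E^n)''}{(E^n)'}\right|=\Big|\sum_{j<n}(E^j)'\Big|\le4d_{n-1}
=\exp(O(\log b_n)).
\]
Let $\psi$ be one of the functions in \eqref{squeeze}. We apply \eqref{disc} with index
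$0$ to $T^n\psi$ and use \eqref{grad}. This gives
\[
\Big|2^{-n}\int\psi\,d\nu_n-\int_{E^{-n}(H)}\psi\Big|
\le C(t+t^2d_{n-1})\exp\big(-b_n+O(b_n^{1/4})\big).
\]
The right side is $o(t^2)$ because $t\ge s_n$. Letting $\eta\to0$ proves the first claim.

If $t\le s'_{n-1}$, then $td_{n-1}\le\exp(-\frac12\sqrt{b_{n-1}})$. By Lemma
\ref{distortion}, $|\zeta_n-z_n|\le2td_{n-1}|z_n|$ for $\zeta\in B$. This is $o(x_n)$,
since $x_n\ge|z_n|/\log x_{n-1}\ge|z_n|/b_{n-1}$. Hence $\zeta_n\in H$.
\end{proof}

The scales between $s_n'$ and $s_n$ are transitional. The next proof shows that they
almost surely play no role, however irregular $h$ may be.

\begin{theorem}\label{below}
Let $L(h)>0$. For $\nu$-almost every $z\in I_k$,
\begin{equation}\label{exactdensity}
\liminf_{\substack{B\ni z\\ \diam B\to0}}\frac{h(\diam B)}{\nu_k(B)}
=\liminf_{t\to0}\frac{h(t)}{\nu_k(\Db(z,t/2))}=\frac4\pi\Lambda_h(z),
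\end{equation}
where $B$ ranges over compact convex sets of positive diameter. Moreover,
$\HH^h(A\cap I)\ge\frac4\pi\int_A\Lambda_h\,d\nu$ for every Borel set $A$.
\end{theorem}

\begin{proof}
Since $L(h)>0$, we have $h(t)/t^2\to\infty$. For large integers $j$ put
\[
\tau_j:=\inf\{t>0:h(t)\le jt^2\}.
\]
Then $\tau_j>0$, $\tau_j\to0$ and $h(\tau_j)\le j\tau_j^2$. For every non-increasing
function $M(t)$,
\begin{equation}\label{sample}
\liminf_{t\to0}\frac{h(t)}{t^2\,2^{M(t)}}=\liminf_{j\to\infty}\frac j{2^{M(\tau_j)}} .
\end{equation}
Indeed, ``$\le$'' is clear. For ``$\ge$'', given $t$ take $j=\lceil h(t)/t^2\rceil$; then
$\tau_j\le t$ and $j\sim h(t)/t^2$. In particular, \eqref{sample} shows that $\Lambda_h$
is a Borel function.

Let $z\in I_k$ be a regular point which satisfies \eqref{avoid} with $a_j=\log(1/\tau_j)$
for large $j$. For small $t$ let $N^+(t)$ be the integer $n$ with $s_n\le t<s_{n-1}$.
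Take $j$ large and put $n:=N(z,\tau_j)$, so that $b_{n-1}<a_j\le b_n$ and
$N^+(\tau_j)\in\{n,n+1\}$. If $j>3^n$, then $j2^{-n}$ and $j2^{-N^+(\tau_j)}$ both exceed
$\frac12(3/2)^n$. If $j\le3^n$, then \eqref{avoid} for $n$ and $n-1$ gives
\begin{equation}\label{plateau}
s_n<\tau_j<s'_{n-1},
\end{equation}
and so $N^+(\tau_j)=n$. Applying \eqref{sample} to $N(z,\cdot)$ and to $N^+$, we conclude
that
\[
\liminf_{t\to0}\frac{h(t)}{t^2\,2^{N^+(t)}}=\Lambda_h(z).
\]
By Lemma \ref{local} and the isodiametric inequality,
$\nu_k(B)\le(\pi/4+o(1))\,t^2\,2^{N^+(t)}$ if $B\ni z$ has diameter $t$. So the first
term in \eqref{exactdensity} is at least the third.

If $\Lambda_h(z)<\infty$, choose a sequence of $j$ along which
$j2^{-N(z,\tau_j)}\to\Lambda_h(z)$. Eventually these $j$ satisfy $j\le3^n$, and hence
\eqref{plateau}. Lemma \ref{local} gives
$\nu_k(\Db(z,\tau_j/2))=(\pi/4+o(1))\,\tau_j^2\,2^n$. So the second term in
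\eqref{exactdensity} is at most the third. As the first term is at most the second,
\eqref{exactdensity} follows.

For the last claim, split $A\cap I_k$ according to the values of $\Lambda_h$, apply Lemma
\ref{density}(a) to each part, and let $k\to\infty$.
\end{proof}

\section{The estimate from above}

\subsection{The escaping set}
To deal with the exceptional points in Theorem \ref{below}, we need a bound which holds
at every escaping point.

\begin{lemma}\label{every}
For every $z\in I_k$ we have $\liminf_{t\to0}\nu_k(\Db(z,t/2))/h_*(t)>0$.
\end{lemma}

\begin{proof}
By \eqref{convex} with $n=0$, there is $a\ge1$ such that $\mu(D(w,s))\ge s^2$ whenever
$w\in H$ and $s\ge a$. For small $t$ let $n$ be minimal with $td_n\ge6a$, and put
$r:=\min\{t/2,1/(8d_{n-1})\}$. Then $r\ge t/(48a)$, and
$rd_n\ge\min\{3a,|z_n|/8\}=3a$. Lemma \ref{distortion} and \eqref{restrict} show that
$\nu_k=\nu_n$ on $D(z,r)$. By the same lemma and \eqref{nuk},
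\[
\nu_k(D(z,r))\ge\frac{2^n}{(2d_n)^2}\,\mu(D(z_n,rd_n/3))\ge\frac{2^nr^2}{36}.
\]
Finally $1/t\le d_n$, so $\log^*(1/t)\le n+C$ by \eqref{max}.
\end{proof}

\begin{theorem}\label{above}
If $L(h)<\infty$, then $\HH^h$ is $\sigma$-finite on $I$ and vanishes on the $\nu$-null
subsets of $I$. If $L(h)=0$, then $\HH^h(I)=0$.
\end{theorem}

\begin{proof}
Let $I_{k,m}$ be the set of $z\in I_k\cap D(0,m)$ for which the lower limit in Lemma
\ref{every} exceeds $1/m$. These sets cover $I$. Lemma \ref{density}(b) gives
$\HH^h(A)\le mL(h)\,\nu_k(A)$ for all $A\subset I_{k,m}$, and $\nu_k(I_{k,m})<\infty$.
\end{proof}

\subsection{Preparations for the Julia set}
For the rest of this section, $E$ has an attracting or parabolic cycle. Let $\Gamma$ be
the parabolic cycle, or the empty set in the attracting case. By Lemma \ref{facts}, $P$
is compact and $P\cap\J=\Gamma$.

In the parabolic case there are a bounded open set $V\supset\Gamma$ and constants
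$q,C_1$ such that
\begin{equation}\label{parabolic}
z\in\J\text{ and }z_0,\dots,z_m\in V
\quad\Longrightarrow\quad\dist(z,\Gamma)\le C_1m^{-1/q}\qquad(m\ge1).
\end{equation}
To see this, let $p\in\Gamma$ and choose $l$ with $E^l(z)=z+a(z-p)^{q+1}+\cdots$ and
$a\ne0$. The function $\omega(z):=-1/(qa(z-p)^q)$ satisfies
$\omega(E^l(z))=\omega(z)+1+o(1)$ as $z\to p$. Points with large $\Re\omega$ lie in the
attracting petals, so $\Re\omega\le C$ on $\J$ near $p$. If $V$ is small, an orbit
follows the cycle while it stays in $V$. So if $z$ is as in \eqref{parabolic} and near
$p$, then $\Re\omega(z)+\frac12\lfloor m/l\rfloor\le C$, which gives the claim. In the
attracting case we put $V:=\emptyset$.

Let $w\ne0$. We call a local branch $\phi$ of $E^{-n}$ at $w$, where $n\ge1$,
\emph{admissible} if $E^{n-1}(\phi(w))\notin P$. If $w\notin P$, every branch is
admissible. If $w\in\Gamma$, then $\phi$ is admissible unless
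$E^{n-1}(\phi(w))\in\Gamma$. The next lemma is a version of the usual area argument for
Poincar\'e series.

\begin{lemma}\label{poincare}
For each $w\ne0$ there is a disc $\Delta=D(w,r)$ to which all admissible branches extend
univalently, such that for every bounded set $U$,
\[
\sum_{\phi\text{ admissible},\ \phi(\Delta)\cap U\ne\emptyset}\ \sup_\Delta|\phi'|^2<\infty .
\]
\end{lemma}

\begin{proof}
The branches of $E^{-1}$ near $w$ differ by multiples of $2\pi i$, and $P$ is compact. So
we can choose $r<|w|/2$ such that every branch $g$ of $E^{-1}$ with $g(w)\notin P$ maps
$D(w,2r)$ into $\C\setminus P$. Then all admissible branches extend univalently to
$D(w,2r)$ and omit $0$ there. By Koebe's theorems, $|\phi'|$ varies on $\Delta$ by a
bounded factor, and $\diam\phi(\Delta)\le C\inf_\Delta|\phi|$. Hence the sets
$\phi(\Delta)$ which meet $U$ lie in a fixed disc.

The basin of the cycle is dense, so $\Delta$ contains a non-periodic point of it. A small
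disc $W\subset\Delta$ around this point satisfies $E^n(W)\cap W=\emptyset$ for all
$n\ge1$. The sets $\phi(W)$ are therefore pairwise disjoint. Since
$\sup_\Delta|\phi'|^2\le C|\phi(W)|/|W|$, the sum is finite.
\end{proof}

If $U$ is a bounded Borel set and $K\subset\C\setminus P$ is compact, we can cover $K$ by
finitely many such discs and obtain
\begin{equation}\label{green}
\sum_{n\ge0}|U\cap E^{-n}(A)|\le C|A|\qquad\text{for all Borel sets }A\subset K .
\end{equation}

\subsection{Covering the Julia set}

\begin{theorem}\label{cover}
Let $U$ be a disc. For small $t$,
\[
|\{\zeta\in U:\dist(\zeta,\J)<t\}|\le C\,2^{-\log^*(1/t)} .
\]
\end{theorem}

\begin{proof}
From section 3 we use only \eqref{convex}, which holds for all large $R$. So we may
assume that $P$, $U$ and $V$ lie in $\{\Re z<R\}$. Put $\rho:=|\lambda|e^{R+1}$ and
$K:=(\J\cap\Db(0,\rho))\setminus V$. This compact set is disjoint from $P$. Choose
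$\delta\in(0,1)$ such that its closed $\delta$-neighborhood $K'$ is also disjoint from
$P$. For a large integer $N$ we define three subsets of $U$.

Let $A_1$ consist of the $\zeta\in U$ whose orbit has $N+1$ consecutive points in $H$.
The first such run starts in $S_N\cap\Db(0,\rho)$, because the preceding point is not in
$H$. By \eqref{green} and \eqref{convex}, $|A_1|\le C2^{-N}$.

Let $A_2$ consist of the $\zeta\in U$ with $\zeta_j\in K'$ for at least $2^N$ indices
$j$. By \eqref{green} and Markov's inequality, $|A_2|\le C2^{-N}$.

Let $A_3$ consist of the $\zeta\in U$ which lie in $D(p,2^{1-N})$ or in
$\phi(D(p,2^{1-N}))$, for some $p\in\Gamma$ and some admissible branch $\phi$ at $p$. By
Lemma \ref{poincare}, $|A_3|\le C4^{-N}$.

Let $m:=\lceil(C_12^N)^q\rceil$ in the parabolic case and $m:=0$ otherwise, and put
$n:=2^N(N+m+1)$. If $\zeta\in U\setminus A_1$, then every $\zeta_j$ with $j\ge1$ is
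obtained from a point of $\Db(0,\rho)$ by at most $N$ iterations. By \eqref{max}, all
these orbits are bounded by a number $M\ge1$ with $\log^*M\le N+C$. Put
\[
t_N:=2^{-N}\delta\,(eM)^{-n}.
\]
Since $n\le C^N$, we have $\log^*(1/t_N)\le N+C_2$ for some constant $C_2$. We claim that
\begin{equation}\label{incl}
\{\zeta\in U:\dist(\zeta,\J)<t_N\}\subset A_1\cup A_2\cup A_3 .
\end{equation}
The theorem follows from this with $N=\log^*(1/t)-\lceil C_2\rceil-1$, for then $t<t_N$.

Suppose that $\zeta\in U\setminus(A_1\cup A_2\cup A_3)$, $z\in\J$ and $|\zeta-z|<t_N$. As
long as $|\zeta_j-z_j|\le1$, we have $|\zeta_{j+1}-z_{j+1}|\le eM|\zeta_j-z_j|$. Hence
\[
|\zeta_j-z_j|<2^{-N}\delta\qquad(0\le j\le n).
\]
For each $j\in\{1,\dots,n\}$ we have $z_j\in K$, or $|z_j|>\rho$, or $z_j\in V$.

The first case implies $\zeta_j\in K'$, so it occurs fewer than $2^N$ times. The second
case implies $x_{j-1}>R+1$ and hence $\zeta_{j-1}\in H$. So it occurs at most $N$ times
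in a row, and never directly after the third case.

The third case occurs at most $m$ times in a row. Otherwise let $j\ge0$ be minimal with
$z_j,\dots,z_{j+m}\in V$. By \eqref{parabolic}, $\zeta_j\in D(p,2^{1-N})$ for some
$p\in\Gamma$. As $\zeta\notin A_3$, we have $j\ge1$, and $\zeta_{j-1}=g(\zeta_j)$ for the
branch $g$ of $E^{-1}$ with $g(p)\in\Gamma$. Then $\dist(z_{j-1},\Gamma)\le C2^{-N}$, so
$z_{j-1}\in V$ if $N$ is large. This contradicts the minimality of $j$.

Thus the indices of the first kind divide the others into at most $2^N$ blocks, each of
length at most $N+m$. This gives $n\le2^N-1+2^N(N+m)$, a contradiction. So \eqref{incl}
holds.
\end{proof}

\begin{corollary}\label{julia}
Let $\Delta$ be a disc. There is $C$ such that
$\HH^h(\phi(\J\cap\Delta))\le Cs^2L(h)$ for all gauge functions $h$, all $s>0$ and all
$s$-Lipschitz maps $\phi:\Delta\to\C$. Moreover, $\HH^h(\J\setminus I)=0$ if
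$L(h)<\infty$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{cover} to a slightly larger disc and count the squares of a grid. We
see that for small $t$ the set $\J\cap\Delta$ can be covered by $C/h_*(t)$ sets of
diameter at most $t$. So $\phi(\J\cap\Delta)$ can be covered by $C/h_*(t/s)$ sets of
diameter at most $t$. Since $h_*(t/s)\ge h_*(t)/(2s^2)$ for small $t$, the first claim
follows by letting $t\to0$ along a sequence which realizes $L(h)$.

The points whose orbits land on $\Gamma$ form a countable set. Let $z\in\J\setminus I$ be
any other point. Its orbit has a finite accumulation point. If this point is in $\Gamma$,
then the orbit enters $V$ infinitely often, and by \eqref{parabolic} it leaves $V$ each
time. So it visits the compact set $(\J\cap E(\overline V))\setminus V$ infinitely often.
In either case the orbit accumulates at a point of $\J\setminus P$.

Cover $\C\setminus P$ by countably many discs $\Delta$ from Lemma \ref{poincare}, with
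centers outside $P$. For one of them, $z$ lies in $\phi(\J\cap\Delta)$ for infinitely
many admissible $\phi$. By the first claim and Lemma \ref{poincare}, the sum of
$\HH^h(\phi(\J\cap\Delta))$ over those $\phi$ for which $\phi(\Delta)$ meets a given
bounded set is finite. The Borel--Cantelli lemma completes the proof.
\end{proof}

\section{The main theorems and their consequences}

\subsection{Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}}

\begin{proof}[Proof of Theorem \ref{main2}]
The statements about $\nu_k$ and $\nu$ were proved in section 3.1. If $L(h)=0$, both
sides of the formula vanish, by Theorem \ref{above} and \eqref{compare}. Let
$0<L(h)<\infty$. Theorem \ref{below} gives ``$\ge$''. By Theorem \ref{above} we may
discard a $\nu$-null set, and assume that \eqref{exactdensity} and $0<\Lambda_h<\infty$
hold throughout $A\cap I_k$. Splitting this set according to the values of $\Lambda_h$
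and applying Lemma \ref{density}(b), we get
$\HH^h(A\cap I_k)\le\frac4\pi\int_A\Lambda_h\,d\nu$. Let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Part (a) and the $\sigma$-finiteness in (b) are contained in Theorem \ref{above}. If
$L(h)>0$, then $\Lambda_h>0$ almost everywhere by \eqref{compare}. So
$\HH^h(I\cap U)>0$ by Theorem \ref{below} and \eqref{support}. If $L(h)=\infty$, then
$\Lambda_h=\infty$ almost everywhere. Since $\HH^h$ is Borel regular, Theorem \ref{below}
shows that every subset of $I$ of finite $\HH^h$-measure is $\nu$-null. Together with
\eqref{support} this gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The first statement and the upper bound follow from Corollary \ref{julia}. The function
$\Lambda_*(z):=\liminf_{t\to0}2^{\log^*(1/t)-N(z,t)}$ is positive at regular points, and
there $\Lambda_h\ge L(h)\Lambda_*$. By Theorem \ref{below},
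$\HH^h(\J\cap U)\ge\frac4\pi L(h)\int_U\Lambda_*\,d\nu$. The integral is positive by
\eqref{support}.
\end{proof}

Theorem \ref{main2} has a consequence which is not evident for irregular gauge functions.

\begin{corollary}
Let $L(h)<\infty$. Then $\HH^h$ is a conformal measure of exponent two on $I$: if $E$ is
injective on a Borel set $A\subset I$, then $\HH^h(E(A))=\int_A|E'|^2\,d\HH^h$.
\end{corollary}

\begin{proof}
We have $\Lambda_h\circ E=2\Lambda_h$, and \eqref{nuk} gives
$\int\psi\,d\nu=2\int T\psi\,d\nu$. Take $\psi=1_A|E'|^2\Lambda_h$.
\end{proof}

\subsection{Siegel discs}
The map $f_\theta(z):=e^{2\pi i\theta}(e^z-1)$ is conjugate by a translation to
$E_\lambda$ with $\lambda=\omega e^{-\omega}$, $\omega=e^{2\pi i\theta}$. Let $r(\theta)$
be the conformal radius at $0$ of its Siegel disc centered at $0$, and put $r(\theta):=0$
if there is none. We use the following result of Geyer
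\cite[Proposition 2.1 and Corollary 2.2]{G}.

\begin{theorem}\label{geyer}
The function $r$ is upper semicontinuous, and positive almost everywhere. If
$0<s<r(\theta)$, there is a sequence $\theta_n\to\theta$ with $r(\theta_n)=s$.
\end{theorem}

If $r(\theta)>0$, let $\psi_\theta$ be the conformal map from $D(0,r(\theta))$ onto the
Siegel disc with $\psi_\theta(0)=0$ and $\psi_\theta'(0)=1$. For $0<s<r(\theta)$ let
$Y(\theta,s)$ be the set of points whose orbit under $f_\theta$ never meets
$\psi_\theta(\Db(0,s))$.

\begin{lemma}\label{siegel}
\begin{enumerate}
\item For $0<\kappa<1$ there is $c(\kappa)>0$ such that
$|Y(\theta,\kappa r(\theta))\cap D(z,t)|\ge c(\kappa)t^2$ whenever $r(\theta)>0$,
$z\in\J(f_\theta)$ and $t>0$.
\item If $\theta_n\to\theta$ and $0<r(\theta_n)=s<r(\theta)$, then
$\dist(z,\J(f_{\theta_n}))\to0$ for every $z\in Y(\theta,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
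(a) Write $Y:=Y(\theta,\kappa r(\theta))$, so that $\J(f_\theta)\subset Y$. By Lemma
\ref{facts} the singular orbit lies in the Julia set, and each Fatou component $\Omega$
is mapped conformally onto the Siegel disc by some iterate. So there is a conformal map
$\phi:D(0,1)\to\Omega$ with $\Omega\setminus Y=\phi(\Db(0,\kappa))$. Put
$\Omega':=\phi(D(0,(1+\kappa)/2))$. Koebe's distortion theorem gives
$|\Omega\setminus Y|\le C_1|\Omega'\cap Y|$.

Suppose that $\Omega\setminus Y$ meets $D(z,t)$. Since $z\notin\Omega$, Koebe's
one-quarter theorem gives $|\phi'(w)|\le4t/(1-\kappa)$ for some $w\in\Db(0,\kappa)$.
Hence $\Omega'\subset D(z,C_2t)$. Here $C_1,C_2\ge1$ depend only on $\kappa$. Summing over
these components, we get $\pi t^2\le(1+C_1)|Y\cap D(z,C_2t)|$ for all $t$, which proves
(a).

(b) If $z\in\J(f_\theta)$, the claim holds because repelling periodic points are dense in
$\J(f_\theta)$ and persist under perturbation. Otherwise the orbit of $z$ lands on a
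Jordan curve $\gamma=\psi_\theta(\partial D(0,s'))$ with $s<s'<r(\theta)$. Suppose that a
disc $W$ around $z$ lies in the Fatou set of $f_{\theta_n}$ for infinitely many $n$. As
$f_\theta$ acts on $\gamma$ as an irrational rotation, finitely many of the sets
$f_\theta^j(W)$ cover $\gamma$. By Rouch\'e's theorem, the corresponding sets
$f_{\theta_n}^j(W)$ cover $\gamma$ for large $n$. So for some $n$ the curve $\gamma$ lies
in a Fatou component of $f_{\theta_n}$. This component is simply connected, so it
contains $\psi_\theta(D(0,s'))$ and is the Siegel disc. Schwarz's lemma gives
$r(\theta_n)\ge s'>s$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Choose $\theta_0$ with $r_0:=r(\theta_0)>0$, and a strictly decreasing sequence
$(r_k)_{k\ge0}$ with positive limit. Put
\[
c_k:=c(r_{k+1}/r_k),\qquad M_0:=1/c_0,\qquad M_{k+1}:=25M_k/c_{k+1}.
\]
Since $h(t)/t^2\to\infty$, we can choose $t_k>0$ such that $t_{k+1}\le t_k/2$ and
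\begin{equation}\label{tk}
h(t)\ge(k+1)M_{k+1}t^2\qquad\text{for }t\le t_k .
\end{equation}
We construct nested compact intervals $\Theta_k$, interior points $\theta_k\in\Theta_k$
with $r(\theta_k)=r_k$, and probability measures $\sigma_k$. The measure $\sigma_k$ will
have density at most $M_k$ with respect to area, and will be concentrated on a bounded
subset of $Y_k:=Y(\theta_k,r_{k+1})$. Let $\Theta_0$ be any compact interval centered at
$\theta_0$, and let $\sigma_0$ be normalized area on $Y_0\cap D(z,1)$ for some
$z\in\J(f_{\theta_0})$.

Suppose that step $k$ is complete. Take a grid of squares of side $t_k$. In each of the
finitely many squares $Q$ with $\sigma_k(Q)>0$, choose a point $y_Q\in Y_k$. By Theorem
\ref{geyer} and Lemma \ref{siegel}(b), there is $\theta_{k+1}$ in the interior of
$\Theta_k$ such that $r(\theta_{k+1})=r_{k+1}$ and each disc $D(y_Q,t_k)$ contains a
repelling periodic point $p_Q$ of $f_{\theta_{k+1}}$. Choose $\Theta_{k+1}\subset\Theta_k$
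centered at $\theta_{k+1}$, of length at most $2^{-k}$, and so short that
\begin{equation}\label{persist}
\J(f_\theta)\cap D(p_Q,t_k)\ne\emptyset\qquad\text{for all $Q$ and all }\theta\in\Theta_{k+1}.
\end{equation}
Define $\sigma_{k+1}$ by spreading each mass $\sigma_k(Q)\le M_kt_k^2$ uniformly over
$Y_{k+1}\cap D(p_Q,t_k)$. By Lemma \ref{siegel}(a), this set has area at least
$c_{k+1}t_k^2$. No point lies in more than $25$ of the discs $D(p_Q,t_k)$, so
$\sigma_{k+1}$ has density at most $M_{k+1}$.

The $\theta_k$ converge to some $\theta\in\bigcap_k\Theta_k$. By upper semicontinuity,
$r(\theta)\ge\lim r_k>0$, so $f_\theta$ has a Siegel disc. In the passage from $\sigma_k$
to $\sigma_{k+1}$, mass is moved by at most $4t_k$. Hence the $\sigma_k$ converge weakly
to a probability measure $\sigma$. By \eqref{persist}, the support of $\sigma$ lies within
distance $2t_k+8t_{k+1}$ of $\J(f_\theta)$ for every $k$, so it is contained in
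$\J(f_\theta)$. For $t_{k+1}\le t\le t_k$ and every $z$, we obtain from \eqref{tk} that
\[
\sigma(D(z,2t))\le\sigma_{k+1}(D(z,10t))\le100\pi M_{k+1}t^2\le\frac{100\pi}{k+1}\,h(t).
\]
So Lemma \ref{density}(a) applies to $\sigma$ with every $c$, and every set of finite
$\HH^h$-measure is $\sigma$-null. Therefore $\J(f_\theta)$ is not a countable union of
sets of finite $\HH^h$-measure.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} A. Avila, X. Buff and A. Ch\'eritat, Siegel disks with smooth boundaries,
\emph{Acta Math.} 193 (2004), 1--30.
\bibitem{B} W. Bergweiler, Iteration of meromorphic functions,
\emph{Bull. Amer. Math. Soc.} 29 (1993), 151--188.
\bibitem{BP} W. Bergweiler and J. Peter, Escape rate and Hausdorff measure for entire
functions, \emph{Math. Z.} 274 (2013); arXiv:1203.0190.
\bibitem{BW} W. Bergweiler and J. Wang, Hausdorff measure of hairs without endpoints in
the exponential family, \emph{Math. Z.} 281 (2015); arXiv:1502.01961.
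\bibitem{BC} X. Buff and A. Ch\'eritat, Quadratic Julia sets with positive area,
\emph{Ann. of Math.} 176 (2012), 673--746.
\bibitem{EL} A. E. Eremenko and M. Yu. Lyubich, Dynamical properties of some classes of
entire functions, \emph{Ann. Inst. Fourier} 42 (1992), 989--1020.
\bibitem{G} L. Geyer, Smooth Siegel discs without number theory: a remark on a proof by
Buff and Ch\'eritat, \emph{Math. Proc. Cambridge Philos. Soc.} 144 (2008). Numbering as
in arXiv:math/0510578.
\bibitem{LY} A. Lasota and J. A. Yorke, On the existence of invariant measures for
piecewise monotonic transformations, \emph{Trans. Amer. Math. Soc.} 186 (1973), 481--488.
\bibitem{M} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces},
Cambridge University Press, 1995.
\bibitem{McM} C. McMullen, Area and Hausdorff dimension of Julia sets of entire
functions, \emph{Trans. Amer. Math. Soc.} 300 (1987), 329--342.
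\bibitem{P1} J. Peter, Hausdorff measure of Julia sets in the exponential family,
\emph{J. London Math. Soc.} 82 (2010). Statements as in arXiv:0903.0757.
\bibitem{P2} J. Peter, Hausdorff measure of escaping and Julia sets for bounded type
functions of finite order, \emph{Ergodic Theory Dynam. Systems} 33 (2013);
arXiv:1102.4933.
\bibitem{UZ} M. Urba\'nski and A. Zdunik, The finer geometry and dynamics of the
hyperbolic exponential family, \emph{Michigan Math. J.} 51 (2003), 227--250.
\end{thebibliography}

\end{document}
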